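\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\vr}{\varepsilon}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\weak}{\mathrm{weak}}
\DeclareMathOperator{\FBL}{FBL}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hilbertian unconditional structure]{Hilbertian unconditional structure in a non-Hilbertian space, and convexity of free Banach lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kwapie\'n characterized Hilbert spaces by two inequalities for sums with random signs. We show that this characterization fails once random signs are replaced by extremal ones. We construct a non-Hilbertian space $X$, an $\ell_2$-sum of finite dimensional spaces up to isomorphism, such that (i) $X$ has type $2$, and $X^*$ has infratype $2$; (ii) every operator from a $C(\Omega)$ space into $X$ or $X^*$ is $2$-summing. Consequently, the finite unconditional sequences in all subspaces and quotients of $X$ and $X^*$ are uniformly equivalent to orthonormal ones, and both free Banach lattices $\FBL[X]$ and $\FBL[X^*]$ are $2$-convex. Moreover, $X$ is a weak Hilbert space. Given $s<1/2$, it can be made to contain $n$-dimensional subspaces whose distance from $\ell_2^n$ is at least a constant multiple of $(\log\log n)^s$.
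\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and preliminaries}\label{sec:intro}

A central aim of the theory of free Banach lattices is to read the geometry of a Banach space $E$ from the lattice $\FBL[E]$ it generates (see \cite{OTTT}). Recall the construction. Let $H_{w^*}[E]$ consist of the positively homogeneous functions on $E^*$ which are weak$^*$ continuous on bounded sets. For such a function $f$, and $1\le p<\infty$, put
$$
\|f\|_p=\sup\Big\{\big(\sum_{i=1}^k|f(x_i^*)|^p\big)^{1/p} : k \in \N, \ \|(x_i^*)_{i=1}^k\|_{p,\weak}\le1\Big\}.
$$
The free $p$-convex Banach lattice $\FBL^{(p)}[E]$ is the closed sublattice generated, in this norm, by the evaluations at points of $E$, and $\FBL[E]=\FBL^{(1)}[E]$.

For an operator $T$ on $E^*$, the function $\phi_T(x^*)=\|Tx^*\|$ satisfies $\|\phi_T\|_p=\pi_p(T)$. Ianina and Oikhberg \cite{IO} used such functions to turn questions about upper bounds in free lattices into questions about summing operators. Convexity admits a similar translation. Say that a Banach space $Y$ has \emph{property $(\Pi)$} if every $2$-summing operator defined on $Y$ is $1$-summing. Equivalently, every operator from a $C(\Omega)$ space into $Y$ is $2$-summing; these are the spaces studied in \cite{DPR}. Then $\FBL[E]$ is $2$-convex precisely when $E^*$ has $(\Pi)$, see \cite[Section 9]{OTTT}.

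If $E$ is a Banach lattice, and both $\FBL[E]$ and $\FBL[E^*]$ are $2$-convex, then $E$ and $E^*$ are $2$-convex \cite[Remark 5.8]{dHT}, so $E$ is isomorphic to a Hilbert space. Does the same conclusion hold for Banach spaces? Some restriction is needed. Spaces of cotype $2$ have $(\Pi)$, and Pisier \cite{Pi83} built a non-Hilbertian space which has cotype $2$ together with its dual. That space is neither reflexive nor of non-trivial type, and it fails the Approximation Property. In the presence of the latter property, cotype $2$ of $E$ and $E^*$ does force $E$ to be Hilbertian \cite{Pi80}, and a recent preprint \cite{OpenAI} shows that finite cotype of $E$ and $E^*$ forces non-trivial type. So the question is whether $(\Pi)$ can replace cotype $2$ in spaces with good structure.

This is a form of a basic problem in the isomorphic theory: do unconditional sums detect Hilbert spaces? By Kwapie\'n's Theorem \cite{Kw}, $Y$ is Hilbertian if and only if $\E\|\sum_i\vr_iy_i\|$ is uniformly equivalent to $(\sum_i\|y_i\|^2)^{1/2}$. With extremal signs in place of random ones, this condition becomes
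\begin{equation}\label{eq:extremal}
\frac1C\min_{\theta_i=\pm1}\Big\|\sum_i\theta_iy_i\Big\|\le\Big(\sum_i\|y_i\|^2\Big)^{1/2}\le C\max_{\theta_i=\pm1}\Big\|\sum_i\theta_iy_i\Big\| .
\end{equation}
The left inequality is called \emph{infratype $2$}. The right one is the \emph{Orlicz property}, and it follows from $(\Pi)$. Talagrand proved that the Orlicz property does not imply cotype $2$ \cite{Ta92}, and that infratype $2$ does not imply type $2$ \cite{Ta04}. His examples are sequence lattices, and a sequence lattice satisfying both halves of \eqref{eq:extremal} is Hilbertian. Indeed, \eqref{eq:extremal} makes all normalized finite unconditional sequences uniformly equivalent to orthonormal ones. This last condition is the weighted form of property (H), which is enjoyed by weak Hilbert spaces; see \cite{Pi88,CS}. To our knowledge, it was not known whether it, or \eqref{eq:extremal}, characterizes Hilbert spaces.

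We answer these questions in the negative. Our main result, Theorem \ref{main}, provides a reflexive space $X$ with a finite dimensional decomposition, not isomorphic to a Hilbert space, for which:
\begin{itemize}
\item $X$ has type $2$ and property $(\Pi)$; in particular, it satisfies \eqref{eq:extremal};
\item $X^*$ has infratype $2$ and cotype $2$; in particular, it also satisfies \eqref{eq:extremal};
\item every normalized finite $\lambda$-unconditional sequence, in any quotient of $X$ or of $X^*$, is equivalent to an orthonormal sequence, with constants depending only on $\lambda$ (Corollary \ref{unconditional});
\item $\FBL[X]$ and $\FBL[X^*]$ are both $2$-convex (Corollary \ref{free}).
\end{itemize}
Thus, cotype $2$ cannot be weakened to $(\Pi)$ in the theorems of Kwapie\'n and Pisier.

The space $X$ is also a weak Hilbert space of a new kind. In a weak Hilbert lattice, the distance between $n$-dimensional subspaces and $\ell_2^n$ grows more slowly than any iterate of the logarithm \cite{NT}. In $X$, it grows at least like $(\log\log n)^s$, where $s<1/2$ may be prescribed.

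Section \ref{sec:tools} prepares the two ingredients of the construction: a conditional Hilbert norm, and a family of random sign matrices. In Section \ref{sec:space} we define $X$, and show that every random choice of its norming functionals splits into three parts. Two of these parts are Hilbertian, and the third is spread over very many coordinates. This splitting yields property $(\Pi)$ in Section \ref{sec:summing}, and type and infratype in Section \ref{sec:type}. Distances to Euclidean spaces are estimated in Section \ref{sec:distance}. The consequences are collected in Section \ref{sec:consequences}.

\begin{remark}
Several ingredients are borrowed. The norm of Lemma \ref{rows} is a dyadic version of the norm behind Babenko's conditional basis of $\ell_2$ \cite{Bab}. Lemma \ref{matrices}(1) is the usual upper restricted isometry estimate (see e.g.~\cite{BDDW}). The use of rapidly growing scales to make subspaces of the tail Euclidean is familiar from \cite{Jo,CS}. For infratype, we rely on a theorem of Banaszczyk \cite{Ban}.
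\end{remark}

All spaces are real. We write $|\cdot|$ for Euclidean norms, $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, $P_W$ for the orthogonal projection onto $W$, and $(\vr_i)$ for independent uniform signs. A vector is \emph{$M$-sparse} if it has at most $M$ non-zero coordinates. The number $s\in(0,1/2)$ is fixed throughout. The letters $C, c$ stand for positive constants depending only on $s$, which may change from line to line. We use Khintchine's inequality in the form $\E|\sum_i a_i\vr_i|\ge|a|/\sqrt3$. For summing operators, type and cotype, see \cite{DJT}.

\section{Row norms and sparse matrices}\label{sec:tools}

Partition $\N$ into the intervals $I_m=\{2^m-1,\ldots,2^{m+1}-2\}$ ($m\ge1$), of length $K_m=2^m$. We refer to $m$ as a \emph{block}, and to $l\in I_m$ as a \emph{scale}. Let $M_1$ be a sufficiently large integer, and put
$$
M_{l+1}=M_l^{30},\qquad n_l=M_l^6,\qquad N_m=M_{2^{m+1}-1}.
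$$
Then, whenever $l\in I_m$,
\begin{equation}\label{eq:parameters}
K_m\le M_l,\qquad \log N_m\le M_l,\qquad \sum_{k<l}n_k\le M_l,\qquad \sum_{k=1}^\infty M_k^{-1/2}\le1 .
\end{equation}
Only the second inequality needs a comment. For $l_0=\min I_m=K_m-1$ we have $\log M_{l_0}\ge30^{K_m-2}$, hence $\log N_m=30^{K_m}\log M_{l_0}\le900(\log M_{l_0})^2\le M_{l_0}$.

In a formula involving a scale $l\in I_m$, the symbols $K,N,M,n$ will mean $K_m,N_m,M_l,n_l$.

\begin{lemma}\label{rows}
There exist $\kappa=\kappa(s)$ and, for each $m$, a Hilbert norm $\|\cdot\|_R$ on $\R^{I_m}$, so that the following hold for every $f \in \R^{I_m}$:
\begin{enumerate}
\item $\|\mathbf 1\|_R=1$, and $\sum_lf(l)^2\le K\|f\|_R^2$.
\item $|f(l)|\le\kappa K^{1/2-s}\|f\|_R$ for every $l\in I_m$.
\item $\|f\mathbf 1_Q\|_R\le\kappa\|f\|_R$ for every final segment $Q$ of $I_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
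Identify the points of $I_m$, in their order, with the dyadic subintervals of $[0,1]$ of length $2^{-m}$. Let $P_k$ be the averaging over dyadic intervals of length $2^{-k}$, and set
$$
\|f\|_R^2=\|f\|_{L_2}^2+\sum_{k=0}^{m-1}4^{sk}\|f-P_kf\|_{L_2}^2 .
$$
Item (1) is clear. Put $\gamma=1/2-s$, $\alpha_0=\|f\|_{L_2}$, and $\alpha_i=2^{s(i-1)}\|f-P_{i-1}f\|_{L_2}$ for $1\le i\le m$. The function $P_if-P_{i-1}f$ is constant on the dyadic intervals of length $2^{-i}$, hence its sup norm is at most $2^{i/2}\|f-P_{i-1}f\|_{L_2}\le2^{1+i\gamma}\alpha_i$. Therefore,
$$
\beta_k:=2^{-k\gamma}\|P_kf\|_\infty\le2\sum_{i\le k}2^{-(k-i)\gamma}\alpha_i\qquad(0\le k\le m).
$$
By Young's inequality, $\sum_k\beta_k^2\le C\|f\|_R^2$. The term $k=m$ gives (2).

Now let $g=f\mathbf 1_Q$. On each dyadic interval of length $2^{-k}$, with at most one exception $\Delta$, the function $g$ equals either $f$ or $0$. Further,
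$$
\int_\Delta|g-P_kg|^2\le\int_\Delta f^2\le\|f-P_kf\|_{L_2}^2+2^{-k}\|P_kf\|_\infty^2 .
$$
Thus $4^{sk}\|g-P_kg\|_{L_2}^2\le2\cdot4^{sk}\|f-P_kf\|_{L_2}^2+\beta_k^2$. Summing over $k$ proves (3).
\end{proof}

Let $H_l=\ell_2^{n_l}$.

\begin{lemma}\label{matrices}
For each $m$ there exist matrices $J_l:\R^{N}\to H_l$ $(l\in I_m)$, with entries $\pm n_l^{-1/2}$, such that:
\begin{enumerate}
\item $|J_la|\le6|a|$ for every $M$-sparse $a$.
\item For every subspace $W\subset H_l$ of dimension $M^2$ there exists a set $\mathcal E$ of at most $M^{12}$ coordinates, so that $|P_WJ_la|\le9M^{-2}|a|$ for every $M$-sparse $a$ vanishing on $\mathcal E$.
\item $\|J_l\|\le8\sqrt{N/n}$, and, for any $u_l\in H_l$ $(l\in I_m)$,
$$
\frac1N\sum_{j=1}^N\Big|\sum_{l\in I_m}\langle J_le_j,u_l\rangle\Big|\ge\frac14\Big(\sum_{l\in I_m}\frac{|u_l|^2}{n_l}\Big)^{1/2}.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
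Choose all the signs independently and uniformly. If $|a|,|v|\le1$, then $\Prob(|\langle J_la,v\rangle|>t/\sqrt n)\le2e^{-t^2/2}$. Recall that the sphere of $\ell_2^d$ has a $1/4$-net of size $9^d$, and that the norm of a matrix is at most twice the maximum of its bilinear form on such nets. Put $r=M^2$. By \eqref{eq:parameters}, there are at most $N^M\le e^r$ non-empty sets $T$ of at most $M$ coordinates. Write $J_{l,T}$ for the restriction of $J_l$ to $\R^T$.

(1) Taking $t=3\sqrt n$, we see that (1) fails with probability at most $2e^r9^{n+M}e^{-9n/2}\le e^{-n}$.

(2) Let $\mathcal U$ be a $1/n$-net, for the operator norm, in the set of contractions $\ell_2^r\to H_l$, with $|\mathcal U|\le(3n)^{nr}$. For fixed $U\in\mathcal U$ and $T$, taking $t=4\sqrt r$ gives
$$
\Prob\big(\|U^*J_{l,T}\|>8\sqrt{r/n}\big)\le2\cdot9^{r+M}e^{-8r}\le e^{-3r}.
$$
For disjoint sets $T$, these events are independent. Let $L=M^{11}$. The probability that, for some $U\in\mathcal U$, the event occurs for $L$ disjoint sets $T$, is at most $(3n)^{nr}e^{-2rL}\le e^{-n}$.

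Suppose this does not happen, and (1) holds. Given $W$, find $U\in\mathcal U$ within $1/n$ of an isometry of $\ell_2^r$ onto $W$. Note that $\sqrt{r/n}=M^{-2}$. If an $M$-sparse unit vector $a$ satisfies $|P_WJ_la|>9M^{-2}$, then $|U^*J_la|>9M^{-2}-6/n\ge8M^{-2}$. So a maximal disjointly supported family of such vectors has fewer than $L$ members. Let $\mathcal E$ be the union of their supports.

(3) Stack the matrices $\sqrt{n_l}J_l$ into a $d\times N$ sign matrix $\Theta$, where $d=\sum_{l\in I_m}n_l\le2N^{1/5}$. The net argument shows that $\|\Theta\|\le8\sqrt N$, except with probability $2\cdot9^{d+N}e^{-8N}\le e^{-N}$. For a unit vector $u\in\R^d$, the variables $|\langle\Theta e_j,u\rangle|$ are independent, bounded by $\sqrt d$, and have mean at least $1/\sqrt3$. By Hoeffding's inequality, their average is below $1/2$ with probability at most $e^{-N/(120d)}$. Hence, with probability at least $1-65^de^{-N/(120d)}\ge3/4$, the average is at least $1/2$ for all $u$ in a $1/32$-net of the sphere. If also $\|\Theta\|\le8\sqrt N$, then it is at least $1/2-8/32=1/4$ on the whole sphere. This is (3).

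The probabilities of all the failures add up to less than $1$.
\end{proof}

These matrices are fixed from now on. The point of item (2) is that a random sparse vector, no coordinate of which is often large, has an almost isotropic image.

\begin{corollary}\label{diffuse}
Suppose $a$ is a random $M$-sparse vector in $\R^N$, with $\E|a|^2\le\rho$, and $\E\, a(j)^2\le M^{-17}$ for every $j$. Then, for every subspace $W\subset H_l$ of dimension at most $M^2$,
$$
\E|P_WJ_la|^2\le162M^{-4}(\rho+M^{-1}).
$$
\end{corollary}

\begin{proof}
Enlarge $W$ to dimension $M^2$, and let $\mathcal E$ be as in Lemma \ref{matrices}(2). Then $|P_WJ_la|\le9M^{-2}|a|+6|a\mathbf 1_{\mathcal E}|$, and $\E|a\mathbf 1_{\mathcal E}|^2\le M^{-5}$.
\end{proof}

We also need to know that there are few sparse vectors.

\begin{lemma}\label{entropy}
Let $G:\R^N\to\ell_2^k$ be linear, and let $\vr=(\vr_1,\ldots,\vr_k)$. There exists a random variable $Z=Z(\vr)$, with $\E Z^2\le CM^2$, so that $\langle Ga,\vr\rangle\le Z|Ga|$ for all $M$-sparse $a$.
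\end{lemma}

\begin{proof}
For each set $T$ of $M$ coordinates, take a $1/2$-net of size at most $5^M$ in the unit sphere of $G(\R^T)$. The union $\mathcal N$ of these nets has at most $(5N)^M\le e^{2M^2}$ points. Put $Z=2\max_{y\in\mathcal N}|\langle y,\vr\rangle|$, and use the standard bound on the maximum of subgaussian variables.
\end{proof}

\section{The space and its norming functionals}\label{sec:space}

An \emph{array} is a finitely supported family of reals $b=(b(j,l))$, where $l\in I_m$ for some $m$, and $j$ runs over a set $\Gamma_m$ of cardinality $N_m$. The sets $\Gamma_m$ are disjoint, and we identify $\R^{\Gamma_m}$ with $\R^{N_m}$. So $b$ has \emph{rows} $b(j,\cdot)\in\R^{I_m}$ and \emph{columns} $b_l\in\R^{N_m}$. Arrays carry the Hilbert norm
$$
\|b\|^2=\sum_j\|b(j,\cdot)\|_R^2 .
$$
Call $b$ \emph{sparse} if each column $b_l$ is $M_l$-sparse. Denote by $\B$ the set of sparse arrays of norm at most $1$. By Lemma \ref{rows}(1),
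\begin{equation}\label{eq:column}
|b_l|\le\sqrt K\qquad(b\in\B).
\end{equation}

Consider finitely supported sequences $v=(v_l)$ with $v_l\in H_l$, paired by $\langle z,v\rangle=\sum_l\langle z_l,v_l\rangle$. The Hilbert norms
$$
|v|_-^2=\sum_lK^{-2s}|v_l|^2,\qquad|z|_+^2=\sum_lK^{2s}|z_l|^2
$$
are dual to each other. For an array $b$, put $Jb=(K^{-1/2}J_lb_l)_l$. Define
\begin{equation}\label{eq:norm}
p(v)=\sup_{b\in\B}\langle Jb,v\rangle,\qquad\|v\|=\max\{|v|_-,p(v)\},
\end{equation}
and let $X$ be the completion. Denote by $X_m$ the subspace $\bigoplus_{l\in I_m}H_l$. Both $|v|_-^2$ and $p(v)^2$ are additive over blocks. Hence $X$ is $\sqrt2$-isomorphic to $(\sum_mX_m)_{\ell_2}$, and in particular, it is reflexive.

\begin{theorem}\label{main}
The space $X$ has the following properties:
\begin{enumerate}
\item $X$ and $X^*$ have $(\Pi)$.
\item $X$ has type $2$, and $X^*$ has infratype $2$.
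\item For every $k\ge3$, $X$ has a $k$-dimensional subspace whose Banach--Mazur distance from $\ell_2^k$ is at least $c(\log\log k)^s$. In particular, $X$ is not isomorphic to a Hilbert space.
\item $X$ is a weak Hilbert space.
\end{enumerate}
\end{theorem}

The proof occupies Sections \ref{sec:summing}--\ref{sec:distance}. Each inequality to be established involves finitely many vectors or functionals. By density, we can and do work in the span $X_0$ of finitely many blocks, which is contractively complemented in $X$; no constant will depend on the number of blocks. Arrays are restricted to the same blocks, which makes $\B$ compact. By \eqref{eq:norm}, the unit ball of $X_0^*$ is the convex hull of $D\cup J\B$, where $D=\{z:|z|_+\le1\}$. In particular,
\begin{equation}\label{eq:dual}
\|z\|_{X^*}\le|z|_+,\qquad\text{and}\qquad\|Jb\|_{X^*}\le\|b\|\ \text{ for sparse }b .
\end{equation}

The next proposition is our main tool.

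\begin{proposition}\label{splitting}
Let $b$ be a random element of $\B$. The positions $(j,l)$ can be partitioned into three non-random sets, so that the corresponding restrictions $b',b'',b'''$ of $b$ have the following properties:
\begin{enumerate}
\item The space $V$ of all arrays supported on the first set consists of sparse arrays, and $\|b'\|\le\kappa$.
\item $|Jb''|_+\le6\kappa$.
\item The columns $a_l$ of $b'''$ are $M$-sparse, $|a_l|\le\sqrt K$, and $\E\, a_l(j)^2\le M^{-29}$ for every $j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Give the row $j$ the weight $w_j=\E\|b(j,\cdot)\|_R^2$, so that $\sum_jw_j\le1$. Assign $(j,l)$ to the first, second, or third set according to whether
$$
w_j\ge M_l^{-1},\qquad M_{l+1}^{-1}\le w_j<M_l^{-1},\qquad\text{or}\qquad w_j<M_{l+1}^{-1}.
$$
The first set has at most $M_l$ positions in column $l$, and it meets each row in a final segment. So (1) follows from Lemma \ref{rows}(3).

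The second set meets each row in at most one position. The columns of $b''$ are sparse, so Lemmas \ref{matrices}(1) and \ref{rows}(2) give
$$
|Jb''|_+^2\le36\sum_lK^{2s-1}|b''_l|^2\le36\kappa^2\sum_j\|b(j,\cdot)\|_R^2\le36\kappa^2 .
$$

Finally, on the third set $\E\,b(j,l)^2\le Kw_j\le KM^{-30}\le M^{-29}$. The bound on $|a_l|$ comes from \eqref{eq:column}.
\end{proof}

With $V$ as above, the formula
$$
q_V(v)=\sup\{\langle Jc,v\rangle:c\in V,\ \|c\|\le1\}
$$
defines a Hilbertian seminorm, and $q_V\le\|\cdot\|$. Items (1) and (2) imply that
\begin{equation}\label{eq:two parts}
\langle J(b'+b''),v\rangle\le\kappa\,q_V(v)+6\kappa|v|_-\qquad(v\in X_0).
\end{equation}
Thus only the third part can cause non-Hilbertian behavior. Corollary \ref{diffuse} applies to its columns. In particular, the operator $\Lambda_l=\E\,(J_la_l\otimes J_la_l)$ satisfies
\begin{equation}\label{eq:covariance}
\tr(P_W\Lambda_l)\le324KM^{-4}\quad\text{whenever }\dim W\le M^2,\qquad\text{hence}\quad\|\Lambda_l\|\le324KM^{-4}.
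\end{equation}

\section{Summing operators on $X$}\label{sec:summing}

\begin{theorem}\label{summing}
Every $2$-summing operator $T$ on $X$ satisfies $\pi_1(T)\le C\pi_2(T)$.
\end{theorem}

Call a seminorm $q$ on $X_0$ \emph{$A$-summing} if $\sum_iq(x_i)\le A\|(x_i)\|_{1,\weak}$ for all finite sequences $(x_i)$. The constants add when seminorms are added. If $\xi$ is a random functional, then the seminorm $v\mapsto\E|\langle\xi,v\rangle|$ is $\E\|\xi\|_{X^*}$-summing. The proof of the theorem relies on:

\begin{lemma}\label{gaussian}
Let $\eta$ be a square integrable random vector in a finite dimensional Hilbert space $\mathcal H$, and let $L:\mathcal H\to X_0^*$ be a contraction. Then $v\mapsto\|\langle L\eta,v\rangle\|_{L_2}$ is $(\frac\pi2\E|\eta|^2)^{1/2}$-summing.
\end{lemma}

\begin{proof}
Let $g$ be a centered Gaussian vector with $\E(g\otimes g)=\E(\eta\otimes\eta)$. Then $\|\langle L\eta,v\rangle\|_{L_2}=\sqrt{\pi/2}\,\E|\langle Lg,v\rangle|$, and $\E\|Lg\|_{X^*}\le(\E|\eta|^2)^{1/2}$.
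\end{proof}

By \eqref{eq:dual}, the lemma applies to the identity on $(X_0^*,|\cdot|_+)$, and to the restriction of $J$ to any space $V$ of sparse arrays.

\begin{lemma}\label{isotropic}
Let $b$ be a random element of $\B$, and put $\rho_l=\E|b_l|^2$. Then the seminorm
$$
q_0(v)=\Big(\sum_l\frac{\rho_l|v_l|^2}{Kn}\Big)^{1/2}
$$
is $C$-summing.
\end{lemma}

\begin{proof}
For each block $m$, let $f_m$ be a centered Gaussian vector in $\R^{I_m}$ with covariance $\sum_{j\in\Gamma_m}\E\,\big(b(j,\cdot)\otimes b(j,\cdot)\big)$, and let $j_m$ be uniformly distributed in $\Gamma_m$. Take all these variables independent. Then $\E f_m(l)^2=\rho_l$, and $\sum_m\E\|f_m\|_R^2=\E\|b\|^2\le1$.

Let $\tilde b$ be the array whose row $j_m$ equals $f_m$ for each $m$, all the other rows being zero. It is sparse, so $\xi=J\tilde b$ satisfies $\E\|\xi\|_{X^*}\le1$. Write $\langle\xi,v\rangle=\sum_mY_m$, where the variables
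$$
Y_m=\sum_{l\in I_m}K^{-1/2}f_m(l)\langle J_le_{j_m},v_l\rangle
$$
are independent and symmetric. Average first over $j_m$, using Lemma \ref{matrices}(3), and then apply the triangle inequality in $\ell_2$:
$$
\E|Y_m|\ge\frac14\E\Big(\sum_{l\in I_m}\frac{f_m(l)^2|v_l|^2}{Kn}\Big)^{1/2}\ge\frac14\sqrt{\frac2\pi}\Big(\sum_{l\in I_m}\frac{\rho_l|v_l|^2}{Kn}\Big)^{1/2}.
$$
By Khintchine's inequality,
$$
\sqrt3\,\E|\langle\xi,v\rangle|\ge\E\big(\sum_mY_m^2\big)^{1/2}\ge\big(\sum_m(\E|Y_m|)^2\big)^{1/2}\ge c\,q_0(v) . \qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{summing}]
Suppose $\pi_2(T)\le1$. The compact set $D\cup J\B$ is norming for $X_0$. By Pietsch Domination Theorem \cite[Theorem 2.12]{DJT}, there are random elements $z$ of $D$ and $b$ of $\B$ with
$$
\|Tv\|\le\|\langle z,v\rangle\|_{L_2}+\|\langle Jb,v\rangle\|_{L_2}\qquad(v\in X_0).
$$
Only second moments matter here, so we can take $z$ and $b$ finitely valued. Split $b$ as in Proposition \ref{splitting}. By Lemma \ref{gaussian}, the seminorms coming from $z$, $Jb'$, and $Jb''$ are $C$-summing. It remains to handle
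$$
\|\langle Jb''',v\rangle\|_{L_2}=\Big\|\sum_lA_lv_l\Big\|_{L_2},\quad\text{where}\quad A_l:H_l\to L_2:v_l\mapsto K^{-1/2}\langle J_la_l,v_l\rangle .
$$

Put $\rho_l=\E|b_l|^2$, and $\bar\rho_l=\rho_l+M^{-1}\le2K$. Let $W_l$ be spanned by eigenvectors belonging to the $M^2$ largest eigenvalues of $A_l^*A_l=K^{-1}\Lambda_l$. By Corollary \ref{diffuse}, these eigenvalues add up to at most $162\bar\rho_lM^{-4}/K$. Every other eigenvalue is at most their average. Since $n=M^6$, we obtain
$$
\|A_lP_{W_l}\|_{\HS}^2\le324M^{-4},\qquad\|A_lP_{W_l^\perp}\|^2\le\frac{162\bar\rho_l}{Kn}\le324M^{-6}.
$$

Next we remove the correlations between different scales. Let $Q_l$ be the orthogonal projection of $L_2$ onto the span of the ranges of $A_k$, $k<l$. By \eqref{eq:parameters}, its rank is at most $M$. Write $A_l=B_l+R_l$, where
$$
B_l=(I-Q_l)A_lP_{W_l^\perp},\qquad R_l=A_lP_{W_l}+Q_lA_lP_{W_l^\perp}.
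$$
Then $\|R_l\|_{\HS}^2\le648M^{-4}$. Hence $\sum_lR_lv_l=\langle\eta,v\rangle$ for a random vector $\eta$ with
$$
\E|\eta|_+^2=\sum_lK^{2s}\|R_l\|_{\HS}^2\le C .
$$
By Lemma \ref{gaussian}, the seminorm $\|\sum_lR_lv_l\|_{L_2}$ is $C$-summing.

The range of $B_l$ lies in that of $Q_{l+1}-Q_l$, so these ranges are mutually orthogonal. Therefore,
$$
\Big\|\sum_lB_lv_l\Big\|_{L_2}^2\le162\,q_0(v)^2+162\sum_l\frac{|v_l|^2}{KMn}.
$$
The seminorm $q_0$ is $C$-summing by Lemma \ref{isotropic}. The last sum equals $\|\langle g,v\rangle\|_{L_2}^2$, where $g$ has independent Gaussian coordinates, of variance $(KMn)^{-1}$ at scale $l$. As $\E|g|_+^2\le\sum_lM_l^{-1}\le1$, one more application of Lemma \ref{gaussian} completes the proof.
\end{proof}

\begin{remark}\label{orlicz}
Let us recall why the inequality of Theorem \ref{summing}, valid for operators on a space $Y$, controls operators into $Y$. If $S:\ell_\infty^k\to Y$ and $T:Y\to\ell_\infty^k$, then
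$$
|\tr(TS)|\le\sum_i\|TSe_i\|\le\pi_1(T)\|S\|\le C\pi_2(T)\|S\| .
$$
By trace duality, $\pi_2(S)\le C\|S\|$. The same estimate follows for operators on any $C(\Omega)$, since its finite dimensional subspaces lie in almost isometric copies of spaces $\ell_\infty^k$. Testing on the unit vectors of $\ell_\infty^k$ gives the Orlicz property.
\end{remark}

\section{Type and infratype}\label{sec:type}

\begin{theorem}\label{type}
The space $X$ has type $2$.
\end{theorem}

\begin{proof}
Take $x_1,\ldots,x_k\in X_0$ with $\sum_i\|x_i\|^2\le1$, and put $S=\sum_i\vr_ix_i$. By Kahane's inequality, it suffices to show that $\E\|S\|\le C$. Any Hilbertian seminorm $q\le\|\cdot\|$ satisfies $\E\,q(S)^2\le1$. In particular, $\E|S|_-\le1$.

For each choice of signs, pick $b=b(\vr)\in\B$ with $p(S)=\langle Jb,S\rangle$. Apply Proposition \ref{splitting} to this random array. The space $V$ does not depend on the signs, so \eqref{eq:two parts} yields
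$$
\E\langle J(b'+b''),S\rangle\le7\kappa .
$$

To deal with $b'''$, fix a scale $l$, and define $U:\ell_2^k\to H_l$ by $Ue_i=(x_i)_l$. Then $S_l=U\vr$, and $\|U\|_{\HS}^2\le K^{2s}\sum_i|x_i|_-^2\le K^{2s}$. Lemma \ref{entropy}, with $G=U^*J_l$, shows that
$$
\langle J_la_l,S_l\rangle=\langle U^*J_la_l,\vr\rangle\le Z\,|U^*J_la_l|,\qquad\E Z^2\le CM^2 .
$$
By \eqref{eq:covariance}, $\E|U^*J_la_l|^2=\tr(U^*\Lambda_lU)\le324K^{1+2s}M^{-4}$. The Cauchy--Schwarz inequality now gives $K^{-1/2}\E\langle J_la_l,S_l\rangle\le CK^sM^{-1}\le CM^{-1/2}$. Summing over $l$, and using \eqref{eq:parameters}, we obtain $\E\langle Jb''',S\rangle\le C$. So $\E\,p(S)\le C$.
\end{proof}

It follows that $X^*$ has cotype $2$. By Maurey's theorem \cite[Corollary 11.16]{DJT}, $X^*$ has $(\Pi)$. Together with Theorem \ref{summing}, this proves Theorem \ref{main}(1).

\begin{theorem}\label{infratype}
The space $X^*$ has infratype $2$.
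\end{theorem}

We use Banaszczyk's theorem \cite{Ban}: if a convex body in $\R^d$ has standard Gaussian measure at least $1/2$, and $|w_i|\le1/5$ for all $i$, then the body contains $\sum_i\theta_iw_i$ for some signs $\theta_i$. Apply it to the intersection of $\{Q\le3\tr Q\}$ with a large ball to obtain:

\begin{lemma}\label{balancing}
If $Q$ is a positive semidefinite quadratic form on $\R^d$, and $w_1,\ldots,w_k\in\R^d$ satisfy $|w_i|\le1$, then $Q(\sum_i\theta_iw_i)\le75\tr Q$ for some signs $\theta_i$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{infratype}]
Let $z_1,\ldots,z_k\in X_0^*$ have norms $t_i>0$, with $\sum_it_i^2=1$. We look for signs with $\|\sum_i\theta_iz_i\|\le C$.

The unit ball of $X_0^*$ is contained in $D+\mathrm{conv}(J\B)$. Hence
$$
z_i=t_i\big(d_i+\E Jb^{(i)}\big),
$$
where $d_i\in D$, and $b^{(i)}$ is a finitely valued random element of $\B$. Let $b$ be the mixture of the $b^{(i)}$, with weights $t_i^2$. Proposition \ref{splitting}, applied to $b$, provides a partition of the positions, which we use to split each $b^{(i)}$. The bounds in items (1) and (2) hold for each of them. The columns $a_l^{(i)}$ of their third parts satisfy
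\begin{equation}\label{eq:conditional}
t_i^2\,\E\,a_l^{(i)}(j)^2\le M^{-29}.
\end{equation}

Put $u_{i,l}=t_iK^{-1/2}J_l\E a_l^{(i)}$. We always have $|u_{i,l}|\le6t_i$. If $t_i\ge M^{-5}$, we can do better. In this case, by \eqref{eq:conditional}, Corollary \ref{diffuse} applies to $a_l^{(i)}$. Taking for $W$ the span of $u_{i,l}$ gives
$$
|J_l\E a_l^{(i)}|^2\le\E|P_WJ_la_l^{(i)}|^2\le324KM^{-4},\qquad\text{so}\quad|u_{i,l}|\le18t_iM^{-2}.
$$
Write $(u_{i,l})_l=u_i^++u_i^-$, where $u_i^+$ is supported on the scales with $t_i\ge M_l^{-5}$, and $u_i^-$ on the other scales. Then
$$
|u_i^+|_+\le Ct_i,\qquad\text{and}\qquad|u_{i,l}^-|\le6M_l^{-5}\ \text{ for every }l .
$$

Consider the Hilbert space $\mathcal H=V\oplus_2(X_0^*,|\cdot|_+)$, and the operator $L:\mathcal H\to X_0^*:(c,z)\mapsto Jc+z$. By \eqref{eq:dual}, $\|L\|\le\sqrt2$. We have $z_i=Lh_i+u_i^-$, where
$$
h_i=\big(t_i\E(b^{(i)})',\ t_id_i+t_i\E J(b^{(i)})''+u_i^+\big),\qquad|h_i|\le Ct_i .
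$$
In the Euclidean space $\R^k\oplus\bigoplus_lH_l$, define
$$
w_i=\big(e_i,(M_l^4u_{i,l}^-)_l\big),\qquad Q(x,y)=\Big|\sum_ix_ih_i\Big|^2+\sum_lK^{2s}M^{-8}|y_l|^2 .
$$
Then $|w_i|^2\le1+36\sum_lM_l^{-2}\le C$. Also, $\tr Q=\sum_i|h_i|^2+\sum_lK^{2s}M^{-2}\le C$. Lemma \ref{balancing} provides signs for which
$$
\Big|\sum_i\theta_ih_i\Big|^2+\Big|\sum_i\theta_iu_i^-\Big|_+^2=Q\Big(\sum_i\theta_iw_i\Big)\le C .
$$
By \eqref{eq:dual}, these signs have the desired property.
\end{proof}

Theorems \ref{type} and \ref{infratype} give Theorem \ref{main}(2).

\section{Distance to Euclidean spaces}\label{sec:distance}

\subsection{The blocks are far from Euclidean}

\begin{proposition}\label{far}
The Banach--Mazur distance from $X_m$ to a Euclidean space is at least $cK_m^s$.
\end{proposition}

\begin{proof}
For $j\in\Gamma_m$, let $y_j=(K^{-1/2}J_le_j)_{l\in I_m}\in X_m$. Then $|y_j|=1$. Moreover, $y_j=Jb$, where $b$ equals $\mathbf 1$ on row $j$, and vanishes elsewhere. By Lemma \ref{rows}(1), $b\in\B$, hence $\|y_j\|\ge\langle y_j,y_j\rangle=1$.

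Let $S=\sum_{j\in\Gamma_m}\vr_jy_j$, so that $S_l=K^{-1/2}J_l\vr$. Clearly $\E|S|_-\le K^{-s}\sqrt N$. Let $Z_l$ be given by Lemma \ref{entropy}, with $G=J_l^*J_l$. For $b\in\B$, Lemma \ref{matrices} and \eqref{eq:column} yield
$$
\langle Jb,S\rangle=\frac1K\sum_{l\in I_m}\langle J_l^*J_lb_l,\vr\rangle\le\frac1K\sum_{l\in I_m}Z_l\cdot8\sqrt{N/n}\cdot6\sqrt K .
$$
As $\E Z_l\le CM$ and $n=M^6$, we get $\E\,p(S)\le C\sqrt N\sum_{l\in I_m}M_l^{-2}\le C\sqrt N/K$. Thus,
$$
\E\|S\|\le CK^{-s}\sqrt N .
$$
On the other hand, if $X_m$ is $\lambda$-isomorphic to a Euclidean space, then $\E\|S\|\ge c\lambda^{-1}\sqrt N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
The dimensions $d_m$ of $X_m$ increase, and $\log d_m\le\log N_m\le30^{2K_m}\log M_1$. Hence $\log\log d_m\le CK_m$. If $d_m\le k<d_{m+1}$, then $\log\log k\le CK_m$, and any $k$-dimensional subspace of $X$ containing $X_m$ will do. The finitely many $k<d_1$ are covered by decreasing $c$.
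\end{proof}

\subsection{$X$ is a weak Hilbert space}

Recall from \cite{Pi88} that $Y$ is a \emph{weak Hilbert space} if there are $\delta,C>0$ with the following property: every finite dimensional $F\subset Y$ has a subspace of dimension at least $\delta\dim F$, which is $C$-isomorphic to a Euclidean space, and $C$-complemented in $Y$.

\begin{proposition}\label{tails}
Suppose $F\subset X$ has dimension at most $n_{l_0}$, and its elements vanish at all scales $l<l_0$. Then $F$ is $C$-isomorphic to a Euclidean space.
\end{proposition}

\begin{proof}
Projecting onto sufficiently many blocks, we can assume that $F\subset X_0$. Let $\mathcal Q$ be the compact convex set of positive semidefinite quadratic forms $Q$ on $F$ with $Q\le\|\cdot\|^2$. We need $Q\in\mathcal Q$ with $Q\ge c$ on the unit sphere of $F$. By the Minimax Theorem, it suffices to find, for each random unit vector $x\in F$, a form $Q\in\mathcal Q$ with $\E\,Q(x)\ge c$. This condition depends only on $\E(x\otimes x)$. So, by Carath\'eodory's Theorem, we can assume that $x$ takes at most $2n_{l_0}^2$ values.

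Pick $b=b(x)\in\B$ with $\langle Jb,x\rangle=p(x)$, and apply Proposition \ref{splitting}. For $l\ge l_0$, all the values of $a_l$ are supported in one set of at most $2n_{l_0}^2M\le2M^{13}$ coordinates. Hence $\E|a_l|^2\le2M^{-16}$. As $x$ vanishes at the other scales, Lemma \ref{matrices}(1) gives
$$
\E\langle Jb''',x\rangle\le\Big(36\sum_{l\ge l_0}K^{2s-1}\E|a_l|^2\Big)^{1/2}\big(\E|x|_-^2\big)^{1/2}\le C\big(\E|x|_-^2\big)^{1/2}.
$$
Combine this with \eqref{eq:two parts} to obtain
$$
1\le\E|x|_-+\E\langle Jb,x\rangle\le C\big(\E|x|_-^2+\E\,q_V(x)^2\big)^{1/2}.
$$
So $Q=(|\cdot|_-^2+q_V^2)/2$ works.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(4)]
Let $F\subset X$ have dimension $k$. Take the largest $l_0$ with $\sum_{l<l_0}n_l\le k/2$. Then $k/2<2n_{l_0}$. The elements of $F$ vanishing at the scales $l<l_0$ form a subspace of dimension at least $k/2$. It contains a subspace $F_0$ of dimension $\lceil k/4\rceil\le n_{l_0}$. By Proposition \ref{tails}, $F_0$ is $C$-isomorphic to a Euclidean space. Since $X$ has type $2$, Maurey's Extension Theorem \cite[Theorem 12.22]{DJT} makes $F_0$ $C$-complemented in $X$.
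\end{proof}

\section{Consequences for unconditional sequences and free lattices}\label{sec:consequences}

By Theorem \ref{main} and Remark \ref{orlicz}, both $X$ and $X^*$ satisfy \eqref{eq:extremal}. For unconditional sequences, the conclusion extends to quotients.

\begin{corollary}\label{unconditional}
Suppose $F$ is a finite dimensional subspace of a quotient of $X$ or of $X^*$, and $(f_i)$ is a normalized $\lambda$-unconditional basis of $F$. Then, for all scalars $(a_i)$,
$$
\frac{1}{C\lambda^2}\Big(\sum_ia_i^2\Big)^{1/2}\le\Big\|\sum_ia_if_i\Big\|\le C\lambda\Big(\sum_ia_i^2\Big)^{1/2}.
$$
\end{corollary}

\begin{proof}
Both $X$ and $X^*$ have infratype $2$. This property passes to subspaces and quotients, so $F$ and $F^*$ have it, with constant $C$. Hence
$$
\Big\|\sum_ia_if_i\Big\|\le\lambda\min_{\theta_i=\pm1}\Big\|\sum_i\theta_ia_if_i\Big\|\le C\lambda|a| .
$$
The biorthogonal functionals $f_i^*$ are $\lambda$-unconditional, and $\|f_i^*\|\le\lambda$. The same reasoning gives $\|\sum_ia_if_i^*\|\le C\lambda^2|a|$. The lower estimate follows by duality.
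\end{proof}

Finally, we return to free lattices.

\begin{corollary}\label{free}
Let $E$ be either $X$ or $X^*$. Then the norms $\|\cdot\|_p$ $(1\le p\le2)$ are equivalent on $H_{w^*}[E]$. Consequently, $\FBL[E]=\FBL^{(2)}[E]$, with equivalent norms. Thus $\FBL[E]$ and $\FBL[E^*]$ are both $2$-convex, although $E$ is a reflexive non-Hilbertian space with a finite dimensional decomposition.
\end{corollary}

\begin{proof}
By \cite[Proposition 3.3]{IO}, a function $f\in H_{w^*}[E]$ satisfies $\|f\|_p\le1$ if and only if $|f|\le\phi_T$ for some operator $T$ on $E^*$ with $\pi_p(T)\le1$. By Theorem \ref{main}(1), $\pi_2(T)\le\pi_p(T)\le\pi_1(T)\le C\pi_2(T)$ for $1\le p\le2$. Hence $\|f\|_2\le\|f\|_p\le C\|f\|_2$.
\end{proof}

\begin{remark}
As $E$ is reflexive, these lattices are also $1$-monotonically bounded, and so have the Fatou property \cite[Corollary 7.2]{IO}. Hence adding the upper bound properties of \cite{IO} to the $2$-convexity of $\FBL[E]$ and $\FBL[E^*]$ still does not force $E$ to be Hilbertian. Note also that $X\oplus X^*$ is isomorphic to its dual and has $(\Pi)$, yet it has neither type $2$ nor cotype $2$.
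\end{remark}

\begin{remark}
We do not know whether $\FBL[E]$ can be lattice isomorphic to $\FBL[\ell_2]$ for a non-Hilbertian space $E$. Corollary \ref{free} shows that convexity alone cannot rule this out.
\end{remark}

\end{document}
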